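\documentclass{amsart}
\usepackage{amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\mathrm{T}}
\newcommand{\Bb}{\mathbf{b}}
\newcommand{\Bc}{\mathbf{c}}
\newcommand{\Be}{\mathbf{e}}
\newcommand{\Bu}{\mathbf{u}}
\newcommand{\Bv}{\mathbf{v}}
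\newcommand{\Bw}{\mathbf{w}}
\newcommand{\Bx}{\mathbf{x}}
\newcommand{\By}{\mathbf{y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tN}{\widetilde{N}}

\begin{document}

\title[Haar distribution of eigenvectors]{Eigenvectors of non-Hermitian random matrices are asymptotically Haar distributed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be an $n\times n$ matrix with iid real subgaussian entries whose first and third moments vanish, for example a random sign matrix. We show that any fixed number of eigenvectors of $N$, viewed as entire vectors in $\C^n$, have an asymptotically rotation invariant law. This holds throughout the spectrum, at resolution $e^{-cn}$, and with relative error $n^{-1/2+o(1)}$ for all events of at least polynomially small probability. In particular, a real eigenvector can be coupled with a uniform point of the sphere so that the two are within distance $e^{-cn}$ with probability $1-n^{-1/2+o(1)}$. For discrete entries this resolution is optimal up to the value of $c$. As applications, we obtain the limit laws of the largest and smallest coordinates of an eigenvector, and the sharp controllability margin of a random network driven from a positive fraction of its nodes.
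\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be an $n\times n$ matrix of iid standard real Gaussian variables. For every orthogonal matrix $O$, the matrices $OGO^{\Tr}$ and $G$ have the same law. An eigenvector of $G$ with a real eigenvalue is therefore uniformly distributed on the unit sphere, and every question about it becomes a question about a Gaussian vector.

This symmetry is lost when the entries are not Gaussian. Luh and O'Rourke \cite{LO} asked which properties of a uniform vector survive. Motivated by control theory, they verified one such property, and they also bounded the minimum distance $\Delta(N)$ between two eigenvalues of $N$.

\begin{theorem}[Follows from Theorems 1.5 and 1.9 in \cite{LO}]\label{thm:LO}
Let $N$ be an $n\times n$ matrix with iid real subgaussian entries of mean zero and unit variance. Then, for $s\ge0$,
\begin{equation}\label{eq:gap}
\P(\Delta(N)\le s)\le Cs^{2/3}n^5+Ce^{-cn}.
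\end{equation}
If the entries are symmetric and $t\ge e^{-cn}$, then the probability that some unit eigenvector $\Bv$ satisfies $|\mathbf 1^{\Tr}\Bv|\le t$ is at most $Cnt+Ce^{-cn}$.
\end{theorem}

Several other properties are known. Upper bounds on the coordinates of eigenvectors appear in \cite{RVdeloc,CL}, and lower bounds on the mass carried by sets of coordinates in \cite{RVnogaps,LOdeloc,LT}. The results closest to ours are those of Dubova, Yang, Yau and Yin \cite{DYYY} and Osman \cite{Os24}. They show, for complex entries, that finitely many projections of bulk eigenvectors are asymptotically Gaussian. For Hermitian matrices the corresponding theorem is due to Bourgade and Yau \cite{BY}, and recent work treats a growing number of projections and the largest coordinate \cite{BL,Os26}.

Each of these results concerns a particular family of statistics. In this paper we determine the law of the whole vector. To our knowledge this has not been done before for any non-Gaussian matrix with independent entries.

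\subsection{Notation}
We write $\|X\|$ for the operator or Euclidean norm and $\|X\|_F$ for the Frobenius norm. The $j$th row of $X$ is $X_j$, and $X_J$ is the matrix of rows indexed by $J$. Constants $C,c>0$ may depend on the law of the entries and on the fixed parameters $k,d,D,K$.

The letter $L$ denotes an arbitrarily large fixed exponent, and all statements are for $n\ge n_0(L)$. The constants $C,c$ do not depend on $L$. Polynomial factors in front of $n^{-L}$ are absorbed without comment. An event holds \emph{with overwhelming probability} if its probability is at least $1-n^{-L}$ for every $L$. Finally, we put
\[
\eps_n=n^{-1/2}\log^{10}n.
\]

\subsection{Eigenvector results}

\begin{assumption}\label{assump}
The matrix $N$ is $n\times n$, and its entries are iid copies of a real subgaussian variable $\xi$ with $\E\xi=0$, $\E\xi^2=1$ and $\E\xi^3=0$.
\end{assumption}

This covers every symmetric subgaussian law of unit variance. No smoothness is required.

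Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $N$ and $\Bv_1,\dots,\Bv_n$ its unit eigenvectors. If $\lambda_j$ is real, we take $\Bv_j$ real and multiply it by an independent random sign. Otherwise we multiply $\Bv_j$ by an independent uniform phase. By \eqref{eq:gap}, the spectrum is simple outside an exponentially unlikely event, on which any measurable choice may be made.

\begin{definition}
Fix $k\ge1$. For a Borel set $\cS\subset\C^k\times(\C^n)^k$, let
\[
\mu_N(\cS)=\E\,\#\big\{(j_1,\dots,j_k)\text{ distinct}:(\lambda_{j_1},\dots,\lambda_{j_k};\Bv_{j_1},\dots,\Bv_{j_k})\in\cS\big\}.
\]
Define $\bar\mu_N$ in the same way with every $\Bv_j$ replaced by $O\Bv_j$, where $O$ is a single Haar distributed orthogonal matrix independent of everything else.
\end{definition}

Thus $\bar\mu_N$ retains only the eigenvalues and the inner products $\Bv_i^*\Bv_j$ and $\Bv_i^{\Tr}\Bv_j$. For the Gaussian matrix, $\mu_G=\bar\mu_G$. Our main result is that this identity is universal.

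\begin{theorem}\label{thm:main}
Let $N$ satisfy Assumption \ref{assump} and fix $k\ge1$. There exists $c>0$ such that the following holds. For every Borel set $\cS$, with $\cS^+$ its open $e^{-cn}$-neighborhood,
\[
\mu_N(\cS)\le(1+\eps_n)\,\bar\mu_N(\cS^+)+n^{-L},\qquad
\bar\mu_N(\cS)\le(1+\eps_n)\,\mu_N(\cS^+)+n^{-L}.
\]
\end{theorem}

The set $\cS$ is arbitrary. It may involve all $n$ coordinates of each vector, and it may confine the eigenvalues to the edge of the spectrum or to the real axis. Since the error is relative, the theorem also applies to rare events, and hence to all $n$ eigenvectors at once.

The eigenvalues and inner products are controlled, up to a constant factor, by our second theorem.

\begin{theorem}\label{thm:ginibre}
In the setting of Theorem \ref{thm:main},
\[
\mu_N(\cS)\le C\mu_G(\cS^+)+n^{-L},\qquad \mu_G(\cS)\le C\mu_N(\cS^+)+n^{-L}.
\]
\end{theorem}

If the entries have a Gaussian component of variance at least $e^{-cn}$, then both theorems hold with $\cS^+$ replaced by $\cS$; see Theorem \ref{thm:smooth}. In that case $\mu_N$ and $\bar\mu_N$ are close in total variation, relative to their mass.

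We record the two basic consequences for a single eigenvector.

\begin{corollary}\label{cor:real}
The expected number of real eigenvalues of $N$ is of order $\sqrt n$. Let $(\lambda,\Bv)$ be distributed according to the normalized restriction of $\mu_N$ (with $k=1$) to real eigenvalues. Then $\Bv$ can be coupled with a uniform point $\Bu$ of the unit sphere of $\R^n$ so that
\[
\P(\|\Bv-\Bu\|>e^{-cn})\le C\eps_n.
\]
\end{corollary}

\begin{corollary}\label{cor:typical}
Let $\Bv$ be chosen uniformly from $\Bv_1,\dots,\Bv_n$. Then $\Bv$ can be coupled with a uniform point $\Bu$ of the unit sphere of $\C^n$ so that, with probability $1-o(1)$,
\begin{equation}\label{eq:typical}
|\Bb^{\Tr}(\Bv-\Bu)|\le\frac{\log n}{\sqrt n}\,|\Bb^{\Tr}\Bu|+e^{-cn}\|\Bb\|\qquad\text{for all }\Bb\in\R^n.
\end{equation}
In particular, $n\max_j|v_j|^2-\log n$ converges in law to a standard Gumbel variable, $n^2\min_j|v_j|^2$ to a standard exponential variable, and $\mathbf 1^{\Tr}\Bv$ to a standard complex Gaussian variable.
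\end{corollary}

\begin{remark}
The resolution $e^{-cn}$ cannot be improved beyond the value of $c$. If $\xi$ takes $a$ values, then the vector in Corollary \ref{cor:real} takes at most $2na^{n^2}$ values. Their $\delta$-neighborhoods cover a fraction at most $2na^{n^2}(C\delta)^{n-1}$ of the sphere.
\end{remark}

\begin{remark}
We do not treat the case $\E\xi^3\neq0$, for which our estimates fall short by a power of $\log n$. We also do not allow $k$ to grow with $n$.
\end{remark}

\subsection{Connection to control theory}
Consider a linear system with transition matrix $N$ in which a separate input is applied at each node of a set $I\subset[n]$. By the Popov--Belevitch--Hautus test, the system is controllable exactly when no left eigenvector $\Bv$ of $N$ vanishes on $I$. The norm $\|\Bv_I\|$ measures how strongly the corresponding mode is coupled to the inputs. Since $N^{\Tr}$ has the law of $N$, we may work with right eigenvectors.

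For $\alpha\in(0,1)$, the coupling for the worst choice of $\alpha n$ driver nodes is
\[
F_\alpha(\Bv)=\min_{|I|\ge\alpha n}\|\Bv_I\|.
\]
Lower bounds for $F_\alpha$, with unspecified constants or logarithmic losses, are given in \cite{RVnogaps,LOdeloc,LT}. Theorem \ref{thm:main} gives the exact value. Let $g$ be a standard Gaussian variable, choose $a$ with $\P(|g|\le a)=\alpha$, and put $m_\alpha^2=\E[g^2;|g|\le a]$. Then $m_\alpha^2\sim\pi\alpha^3/6$ as $\alpha\to0$.

\begin{corollary}\label{cor:control}
Fix $\alpha\in(0,1)$ and $\delta>0$. With overwhelming probability, every unit eigenvector of $N$ satisfies $F_\alpha(\Bv)\ge m_\alpha-\delta$, and every real one satisfies $F_\alpha(\Bv)\le m_\alpha+\delta$.
\end{corollary}

\subsection{Overview and outline}
If two rows of a matrix and the two matching columns are Gaussian, then its law is invariant under conjugation by rotations of that coordinate plane. We show that making these entries Gaussian changes the density of an eigenvector by a factor $1+n^{-1+o(1)}$. The logarithm of the density therefore moves by only $n^{-1+o(1)}$ in one step of Kac's random walk on the orthogonal group. That walk has spectral gap of order $1/n$, so the density is constant up to $n^{-1/2+o(1)}$. The density itself is never computed, and no result on eigenvalue universality is used.

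The replacement is done one row at a time, in Section \ref{sec:row}. Given the other rows, an invariant subspace is determined by its characteristic polynomial $q$. The Kac--Rice density of $q$ depends on the off-diagonal part of the remaining row only through its projection onto a subspace of bounded dimension. A local Edgeworth expansion applies to this projection if the subspace is delocalized and has no arithmetic structure. These two facts are proved in Sections \ref{sec:deloc} and \ref{sec:arith}. Section \ref{sec:kac} contains the argument with Kac's walk. In Section \ref{sec:complete}, we remove an exponentially small smoothing and deduce the corollaries.

Several ingredients come from earlier work. Section \ref{sec:deloc} develops the row and column deletion method of Rudelson and Vershynin \cite{RVdeloc}. Section \ref{sec:arith} adapts their covering argument for the least common denominator \cite{RVLO}, which was applied to eigenvectors in \cite{RVnogaps,LO}. Replacing a row by a Gaussian one at very small scales was used for the least singular value in \cite{SSS}; see also \cite{HC}. The passage from a spectral gap to concentration follows Gromov and Milman \cite{GM}.

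\section{Delocalization of Invariant Subspaces}\label{sec:deloc}

Let $0<\sigma\le1$, let $g$ be a standard Gaussian variable independent of $\xi$, and put
\[
\zeta=(\xi+\sigma g)/\sqrt{1+\sigma^2}.
\]
We call a matrix or vector \emph{admissible} if its entries are independent and each is distributed either as $\zeta$ or as $g$. All such entries have mean zero, variance one and third moment zero, and they are uniformly subgaussian. Our estimates are uniform in $\sigma$ and over admissible laws. The letter $M$ denotes an admissible $n\times n$ matrix.

The goal of this section is the following result. The last row of the equation is omitted because that row will later be resampled.

\begin{proposition}\label{prop:deloc}
Fix $d$ and $K$. With overwhelming probability, the following holds for all $T\in\C^{d\times d}$ with $\|T\|\le K\sqrt n$ and all $X\in\C^{n\times d}$ such that the first $n-1$ rows of $MX-XT$ vanish:
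\begin{equation}\label{eq:deloc}
\max_{j<n}\|X_j\|\le\frac{C\log n}{\sqrt n}\|X\|_F,\qquad \sum_{j<n}\|X_j\|^4\le\frac Cn\|X\|_F^4.
\end{equation}
Moreover, if $T$ is real, there is a real polynomial $e$, depending only on $T$, with
\begin{equation}\label{eq:lastrow}
\|e(T)\|\le\frac C{\sqrt n},\qquad \|X_n(I-Te(T))\|\le\frac{C\log n}{\sqrt n}\|X\|_F.
\end{equation}
\end{proposition}

We use the following standard consequences of the Hanson--Wright inequality \cite{RVHW}.

\begin{lemma}\label{lem:HW}
Let $\Bx$ be an admissible vector and $\Gamma$ a fixed complex matrix.
\begin{enumerate}
\item[(i)] If $\|\Gamma\|\le s$, $\|\Gamma\|_F\le h$ and $0<t\le1$, then
\[
\P\big(\big|\|\Gamma\Bx\|^2-\|\Gamma\|_F^2\big|>th^2\big)\le2e^{-ct^2h^2/s^2}.
\]
\item[(ii)] For every $\Bb$, we have $\P(\|\Gamma\Bx-\Bb\|\le\|\Gamma\|_F/2)\le2e^{-c\|\Gamma\|_F^2/\|\Gamma\|^2}$.
\item[(iii)] An admissible matrix with $\ell$ rows, restricted to a fixed subspace of dimension $r$, has norm at most $C\sqrt{\ell+r}$ with probability at least $1-2e^{-\ell}$.
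\end{enumerate}
\end{lemma}

We fix $K_0$ so that $\|M\|\le K_0\sqrt n$ with probability at least $1-2e^{-n}$.

\subsection{Deleting rows}
For an admissible $m\times m$ matrix $A$, a matrix $T\in\C^{d\times d}$ and $J\subset[m]$, define
\[
\Phi_J(X)=(AX-XT)_{J^c},\qquad X\in\C^{m\times d}.
\]
Norms of such operators refer to the Frobenius norm on matrices.

\begin{lemma}\label{lem:rect}
Let $n/2\le m\le n$ and $\log^2n\le\ell=|J|\le n/4$. Each of the following holds with probability at least $1-e^{-c\ell}$.
\begin{enumerate}
\item[(a)] For fixed $z\in\C$, the $m-\ell$ singular values of $(A-z)_{J^c}$ satisfy $\sum_is_i^{-2}\le4n/\ell$.
\item[(b)] For fixed $T$ with $\|T\|\le K\sqrt n$, the map $\Phi_J$ is onto, its pseudoinverse has norm at most $n^{2d}$, and
\[
\|(AX)_J\|_F\le C_2\sqrt\ell\,\|X\|_F\qquad\text{for all }X\in\ker\Phi_J.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:HW}(ii) to an orthogonal projection. Each row of $(A-z)_{J^c}$ is at distance at least $\sqrt\ell/2$ from the span of the others, except with probability $2e^{-c\ell}$. The negative second moment identity \cite{TV10} says that $\sum s_i^{-2}$ is the sum of the inverse squares of these distances. This proves (a).

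For (b), multiply on the right by a unitary matrix to make $T$ upper triangular, and assume (a) for each diagonal entry of $T$. The equation $\Phi_J(X)=F$ can then be solved one column at a time, and each step costs a factor $O(n)$ in norm. This gives the first two claims, which involve only the rows in $J^c$. The kernel has dimension $d\ell$, so the columns of its elements span a space of dimension at most $d^2\ell$. This space is independent of $A_J$, and Lemma \ref{lem:HW}(iii) applies.
\end{proof}

Lemma \ref{lem:rect} will suffice when $T^{-1}$ is small. When $T$ itself is small we use the columns of $A$, in an induction on the number of deleted rows.

\begin{lemma}\label{lem:small}
There exist $\tau,c_1,C_1>0$ such that the following holds. Let $\|T\|\le\tau\sqrt n$, let $|J|=\ell\ge\log^2n$, and let $n-\ell\le m\le n$. With probability at least $1-e^{-c_1\ell}$,
\[
\|X_J\|_F\le C_1\sqrt{\ell/n}\,\|X\|_F\qquad\text{for all }X\in\ker\Phi_J.
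\]
\end{lemma}

\begin{proof}
We will choose an integer $\beta\ge2$, then $C_1\ge\sqrt{10\beta}$, and then $\tau=\min(1,C_2/C_1)$. Unlabelled constants in this proof do not depend on these choices. The claim is trivial for $\ell\ge n/C_1^2$. For smaller $\ell$, assume it for $\ell'=\beta\ell\le n/10$.

\emph{Step 1: a lower bound on blocks.} Let $A'$ be the principal submatrix of $A$ indexed by $J^c$. Its size is at least $n-\ell'$. Inside $J^c$ choose disjoint sets $J_0,J_1,\dots,J_p$ with $|J_0|=\ell$, with $|J_i|=\ell'-\ell$ for $i\ge1$, and with $p\ge n/(4\ell')$. Let $\cL$ be the pseudoinverse of the map $\Phi_{J_0}$ associated with $A'$.

Condition on $A'$. We assume that it satisfies Lemma \ref{lem:rect}(b) for $J_0$, so that $\|\cL\|\le n^{2d}$. We also assume that it satisfies Lemma \ref{lem:rect}(b) and the induction hypothesis for each $J_0\cup J_i$. If $F$ is supported on the rows $J_i$, then $X'=\cL F$ lies in $\ker\Phi_{J_0\cup J_i}$. Hence
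\begin{equation}\label{eq:block}
\|F\|_F=\|(A'X'-X'T)_{J_i}\|_F\le(C_2+\tau C_1)\sqrt{\ell'}\,\|X'\|_F\le2C_2\sqrt{\ell'}\,\|\cL F\|_F.
\end{equation}

\emph{Step 2: truncation.} Fix $\Sigma\in\C^{d\times d}$ with $\|\Sigma\|_F=1$. Put $\cL_\Sigma(F)=\cL(F\Sigma)$, and let $s_1\ge s_2\ge\cdots$ be the singular values of $\cL_\Sigma$. Some row of $\Sigma$, say row $a$, has norm at least $d^{-1/2}$. The matrices supported on column $a$ and rows $J_i$ form, for $1\le i\le p$, mutually orthogonal spaces of dimension at least $\ell'/2$. By \eqref{eq:block}, $\cL_\Sigma$ is bounded below by $c/\sqrt{\ell'}$ on each of them.

Compose $\cL_\Sigma$ with the projection that removes its top $\lfloor\ell'/4\rfloor$ left singular vectors. In each of the $p$ spaces, a subspace of dimension at least $\ell'/4$ is unaffected. Therefore $\sum_{j>\ell'/4}s_j^2\ge cn/\ell'$. Either more than $\ell'/4$ of the $s_j$ exceed $\sqrt n/\ell'$, or none with $j>\ell'/4$ does. In both cases
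\[
h^2:=\sum_j\min\big(s_j,\sqrt n/\ell'\big)^2\ge cn/\ell'.
\]
Let $\widetilde\cL$ be obtained from $\cL_\Sigma$ by truncating its singular values at $\sqrt n/\ell'$. Then $\|\widetilde\cL F\|_F\le\|\cL_\Sigma F\|_F$ for all $F$.

\emph{Step 3: the columns in $J$.} Let $B$ be the block of $A$ with rows $J^c\setminus J_0$ and columns $J$. It is independent of $A'$. Consider the Hermitian form
\[
Q(W)=\|\widetilde\cL(BW)\|_F^2,\qquad W\in\C^{\ell\times d}.
\]
If $W^*W=I$, then $\E Q(W)=h^2$. If $\|W\|_F=1$, then the linear map $B\mapsto\widetilde\cL(BW)$ has norm at most $\sqrt n/\ell'$ and Frobenius norm at most $h$. By Lemma \ref{lem:HW}(i) and a $1/4$-net of the unit sphere,
\[
|Q(W)-\E Q(W)|\le\frac{h^2}{2d}\|W\|_F^2\qquad\text{for all }W,
\]
except with probability $2\cdot9^{2d\ell}e^{-c\ell'}$. Choose $\beta$ so that this is at most $e^{-\ell}$. Then $\|\cL(BW\Sigma)\|_F^2\ge h^2/2$ whenever $W^*W=I$.

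Take a union bound over an $n^{-3d-2}$-net of the matrices $\Sigma$, which has $n^{O(1)}$ points. Every $Y\in\C^{\ell\times d}$ with $\|Y\|_F=1$ has the form $W\Sigma$. Since $\|\cL\|\le n^{2d}$, and since we may assume $\|B\|\le K_0\sqrt n$, we obtain
\[
\|\cL(BY)\|_F\ge c_3\sqrt{n/\ell'}\,\|Y\|_F\qquad\text{for all }Y.
\]
Now let $X\in\ker\Phi_J$. The matrix $A'X_{J^c}-X_{J^c}T$ equals $-BX_J$ on the rows outside $J_0$. As the pseudoinverse gives the solution of least norm, $\|X\|_F\ge\|\cL(BX_J)\|_F$. This proves the claim with $C_1=\max(\sqrt{10\beta},\sqrt\beta/c_3)$.

The total failure probability is at most $e^{-c\ell}+n(e^{-c\ell'}+e^{-c_1\ell'})+n^{O(1)}e^{-\ell}$. This is at most $e^{-c_1\ell}$ for $c_1=\min(c,1)/2$, because $\ell'\ge2\ell\ge2\log^2n$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:deloc}}
For nonempty $I\subset[n]$ put $\ell(I)=\lceil C(|I|\log(en/|I|)+\log^2n)\rceil$, with $C$ large. We first prove that
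\begin{equation}\label{eq:subsets}
\|X_I\|_F\le C\sqrt{\ell(I)/n}\,\|X\|_F
\end{equation}
in two cases: for all $I\subset[n]$ when $\|T\|\le\tau\sqrt n$, and for all $I\subset[n-1]$ when $\|T^{-1}\|=O(n^{-1/2})$.

We may assume $\ell(I)\le n/4$. Fix a set $J\supset I\cup\{n\}$ of size $\ell(I)$. Apply Lemmas \ref{lem:rect}(b) and \ref{lem:small} to $M$, for all $I$ and all $T'$ in $n^{-2d-2}$-nets of the relevant balls. By the choice of $\ell(I)$, all these events hold together with overwhelming probability.

Given $(X,T)$, let $T'$ be the nearest point of the net. By the bound on the pseudoinverse, $X$ is within $n^{-2}\|X\|_F$ of an element of the kernel of the map $\Phi_J$ associated with $T'$. In the first case, \eqref{eq:subsets} now follows from Lemma \ref{lem:small}. In the second case $X_I=(MX)_IT^{-1}$, and it follows from Lemma \ref{lem:rect}(b).

Next, every $T$ with $\|T\|\le K\sqrt n$ can be written as $P(T_1\oplus T_2)P^{-1}$, where
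\[
\|P\|,\|P^{-1}\|\le C,\qquad\|T_1\|\le\tau\sqrt n,\qquad\|T_2^{-1}\|\le C/\sqrt n,
\]
and the spectra of $T_1$ and $T_2$ are separated by a circle about the origin. Here $\tau$ is small enough for all dimensions up to $d$, and one block may be empty. To see this, divide by $\sqrt n$. For a single matrix, use its Jordan form, with the nilpotent blocks scaled to have norm at most $\tau/2$. Riesz projections are continuous, so the decomposition persists in a neighborhood. Compactness then gives uniform constants.

The two blocks of columns of $XP$ solve the equation for $T_1$ and $T_2$. Hence \eqref{eq:subsets} holds for every $T$ and all $I\subset[n-1]$. It follows that the $i$th largest of the numbers $\|X_j\|^2$, $j<n$, is at most
\[
\frac Cn\Big(\log\frac{en}i+\frac{\log^2n}i\Big)\|X\|_F^2.
\]
This gives \eqref{eq:deloc}. Finally, $P(0\oplus T_2^{-1})P^{-1}$ is a polynomial $e(T)$, which can be taken real if $T$ is real. The matrix $X(I-Te(T))$ involves only the block belonging to $T_1$. So \eqref{eq:lastrow} follows from the first case with $I=\{n\}$. \qed

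\section{Arithmetic Structure of Invariant Subspaces}\label{sec:arith}

Write
\begin{equation}\label{eq:blocks}
M=\begin{pmatrix}A&\Bc\\ \Bx^{\Tr}&h\end{pmatrix},\qquad A\in\R^{(n-1)\times(n-1)}.
\end{equation}
Fix $D$. A \emph{solution} is a triple $(U,\Theta,\Bb)$, where $U\in\R^{(n-1)\times D}$ has orthonormal columns, $\Theta\in\R^{D\times D}$ has spectral radius at most $K_0\sqrt n$, $\Bb\in\R^D$ is a row vector, and
\begin{equation}\label{eq:solution}
AU+\Bc\Bb=U\Theta.
\end{equation}

\begin{proposition}\label{prop:structure}
There exists $c_4>0$ such that, with overwhelming probability, every solution has the following properties.
\begin{enumerate}
\item[(i)] $\|\Theta\|\le C\sqrt n$ and $\|\Bb\|\le C$.
\item[(ii)] $\max_j\|U_j\|\le Cn^{-1/2}\log n$ and $\sum_j\|U_j\|^4\le C/n$.
\item[(iii)] For some real polynomial $e$, the matrix $E=e(\Theta)$ satisfies $\|E\|\le Cn^{-1/2}$ and $\|\Bb(I-\Theta E)\|\le Cn^{-1/2}\log n$.
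\item[(iv)] For every admissible vector $\Bx'$ and all $\theta\in\R^D$ with $\|\theta\|\le e^{c_4n}$,
\[
\big|\E_{\Bx'}\exp(i\,\Bx'\cdot U\theta)\big|\le e^{-c\|\theta\|^2}+e^{-2Dc_4n}.
\]
\end{enumerate}
\end{proposition}

We need a preliminary lemma for part (i).

\begin{lemma}\label{lem:krylov}
With overwhelming probability, $\|P(A)\Bc\|\ge cn^{(D+1)/2}$ for every monic polynomial $P$ of degree $D$.
\end{lemma}

\begin{proof}
Assume $\|M\|\le K_0\sqrt n$. A factor $A-z$ with $|z|\ge2K_0\sqrt n$ is bounded below by $K_0\sqrt n$. So it suffices to treat monic $P$ of degree $D'\le D$ whose roots have modulus at most $2K_0\sqrt n$, with $D'$ in place of $D$ in the conclusion.

Fix such a $P$, and apply Lemma \ref{lem:rect}(a) with $\ell=\lfloor n/(8D)\rfloor$ at each root $z$. At most $2\ell$ singular values of $A-z$ are below $c\sqrt n$. Thus $P(A)$ is bounded below by $cn^{D'/2}$ on a subspace of codimension at most $n/4$. Hence $\|P(A)\|_F\ge cn^{(D'+1)/2}$, while $\|P(A)\|\le Cn^{D'/2}$. By Lemma \ref{lem:HW}(ii), the claim for $P$ fails with probability at most $e^{-cn}$. A union bound over a $1$-net of the roots completes the proof.
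\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:structure}]
Assume $\|M\|\le K_0\sqrt n$, and let $Q$ be the characteristic polynomial of $\Theta$. Iterate \eqref{eq:solution} and use $Q(\Theta)=0$. For every $\Bu$ in the column space of $U$, this gives $Q(A)\Bu=P(A)\Bc$ for some $P$ of degree less than $D$. By Lemma \ref{lem:krylov},
\[
\|\Bc-\Bu\|\ge\frac{\|(Q-P)(A)\Bc\|}{\|Q(A)\|}\ge c\sqrt n.
\]
Applying $I-UU^{\Tr}$ to \eqref{eq:solution} now gives $\|\Bb\|\le C$, and then $\|\Theta\|\le C\sqrt n$. This is (i). Parts (ii) and (iii) are Proposition \ref{prop:deloc} for $X=\binom U\Bb$.

For (iv), consider any $U$ with orthonormal columns that satisfies (ii). Put $\Bw=U\theta$. There is $c_5>0$ such that, for $\|\theta\|\le c_5\sqrt n$,
\[
\dist(\Bw,\Z^{n-1})^2\ge\|\theta\|^2-4\sum_jw_j^4\ge\|\theta\|^2/4.
\]
For a small constant $0<\gamma<c_5/2$, define
\[
\rho(U)=\inf\big\{\|\theta\|:\|\theta\|\ge c_5\sqrt n,\ \dist(U\theta,\Z^{n-1})\le\gamma\sqrt n\big\}.
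\]
In the rest of the proof $C$ and $c$ do not depend on $\gamma$.

Let $\tilde\zeta$ be the difference of two independent copies of $\zeta$. The characteristic functions of $\zeta$ and of $g$ at a point $u$ are both bounded in modulus by $\exp(-4\E\dist(u\tilde\zeta/2\pi,\Z)^2)$. Also $\P(1\le|\tilde\zeta|\le K_1)\ge c$ for some constant $K_1$. Therefore
\begin{equation}\label{eq:char}
\big|\E_{\Bx'}\exp(i\,\Bx'\cdot U\theta)\big|\le\exp\big(-c\min(\|\theta\|^2,\gamma^2n)\big)\qquad\text{for }\|\theta\|\le\rho(U)/K_1.
\end{equation}
We will take $2Dc_4\le c\gamma^2$. It then suffices to exclude solutions with $r\le\rho(U)\le2r$, for each of $O(n)$ dyadic values $r\in[c_5\sqrt n,K_1e^{c_4n}]$.

Fix $r$ and put $\delta=\gamma\sqrt n/r$, so that $e^{-c_4n}\le\delta<1$. By Esseen's inequality and \eqref{eq:char}, any such $U$ satisfies
\[
\sup_{\By}\P(\|\Bx'^{\Tr}U-\By\|\le t)\le Ct^D\qquad\text{for all }t\ge\delta.
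\]
Consequently $\E\exp(-\|\Bx'^{\Tr}U-\By\|^2/\delta^2)\le C\delta^D$. Condition on $\Bc$ and use the independence of the rows of $A$. For a fixed triple and any constant $C'$, Markov's inequality gives
\begin{equation}\label{eq:tensor}
\P\big(\|AU+\Bc\Bb-U\Theta\|_F\le C'\delta\sqrt n\big)\le(C\delta)^{D(n-1)},
\end{equation}
where $C$ depends on $C'$.

After an orthogonal change of basis in $\R^D$, the first column of $U$ is within $\delta$ of $\mathbf p/\rho(U)$, for some $\mathbf p\in\Z^{n-1}$ with $\|\mathbf p\|\le3r$. There are at most $(Cr/\sqrt n)^{n-1}$ such $\mathbf p$, and $C/\delta$ values of $\rho(U)$ suffice. We use volumetric nets for the other columns, for $\Theta/\sqrt n$ and for $\Bb$. Thus the deterministic set of triples satisfying (i), (ii), $r\le\rho(U)\le2r$ and this normalization has a $C\delta$-net, chosen inside the set, of size at most
\[
(Cr/\sqrt n)^{n-1}(C/\delta)^{(D-1)(n-1)+D^2+D+1}.
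\]
If a triple in the set is a solution, then a point of the net satisfies the event in \eqref{eq:tensor}. The probability of this is at most $(C\gamma)^{n-1}e^{(D^2+D+1)c_4n}$. Choose $\gamma$ with $C\gamma\le e^{-2}$, and then $c_4$ small.
\end{proof}

Properties (ii) and (iv) give a local Edgeworth expansion. Let $\varphi$ be the standard Gaussian density on $\R^D$. From now on we assume
\begin{equation}\label{eq:sigma}
e^{-c_0n}\le\sigma\le1,\qquad c_0=c_4/4.
\end{equation}

\begin{lemma}\label{lem:edgeworth}
Let $U$ have orthonormal columns and satisfy (ii) and (iv). Let $\Bx^0,\Bx^1$ be admissible vectors whose entries have the same laws outside $J\subset[n-1]$. For $a=0,1$, the row vector $(\Bx^a)^{\Tr}U$ has a continuous density $p_a$, and
\[
p_a=\varphi\cdot(1+P_a)+O(n^{-L})
\]
uniformly on $\R^D$. Here $P_a$ is a polynomial of degree $O_L(1)$ with coefficients $O_L(1/n)$, and
\[
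|P_1(\By)-P_0(\By)|\le C(1+\|\By\|^4)\sum_{j\in J}\|U_j\|^4\qquad\text{for }\|\By\|\le2\log n.
\]
\end{lemma}

\begin{proof}
We use Fourier inversion. Frequencies with $\log^2n\le\|\theta\|\le e^{c_4n}$ contribute $O(n^{-L})$, by (iv). For larger frequencies, the Gaussian components of the entries bound the characteristic function by $e^{-\sigma^2\|\theta\|^2/4}\le e^{-\|\theta\|}$.

For $\|\theta\|\le\log^2n$, the third cumulants vanish, so the characteristic function is $\exp(-\|\theta\|^2/2+\Psi_a(\theta))$ with
\[
\Psi_a(\theta)=\sum_{r\ge4}\sum_j\frac{\kappa^a_{r,j}}{r!}\,(iU_j\theta)^r,\qquad\frac{|\kappa^a_{r,j}|}{r!}\le C^r.
\]
By (ii), truncating this series and the exponential series at a finite order gives $e^{\Psi_a}=1+R_a(i\theta)+O(n^{-L-1})$. Here $R_a$ is a real polynomial with coefficients $O_L(1/n)$. We set $\varphi P_a=R_a(-\nabla)\varphi$.

Put $\kappa=\sum_{j\in J}\|U_j\|^4$. Only indices in $J$ contribute to $\Psi_1-\Psi_0$. So the terms of degree four in $R_1-R_0$ have coefficients $O(\kappa)$, and all other terms have coefficients $O_L(\kappa n^{-1/2}\log n)$. The last claim follows.
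\end{proof}

\section{Replacing One Row}\label{sec:row}

Fix $d$. Let $\mathcal V$ be the set of real $n\times d$ matrices with orthonormal columns. For a function $H\ge0$ on $\mathcal V\times\R^{d\times d}$, define
\[
\nu_M(H)=\E\sum_WH(V,V^{\Tr}MV).
\]
The sum is over the $d$-dimensional real invariant subspaces $W$ of $M$, and $V$ is a uniformly random orthonormal basis of $W$. The spectrum of $M$ is almost surely simple, so $\nu_M$ is a measure of mass at most $n^d$.

Let $\cG$ be the set of pairs $(V,T)$ with
\[
\|T\|\le K_0\sqrt n,\qquad\max_j\|V_j\|\le\frac{C\log n}{\sqrt n},\qquad\sum_j\|V_j\|^4\le\frac Cn.
\]
Apply Proposition \ref{prop:deloc} twice, once omitting the last row and once omitting the first. For large $C$ this gives
\begin{equation}\label{eq:good}
\nu_M(\cG^c)\le n^{-L}\qquad\text{for every admissible }M.
\end{equation}
In this section we assume \eqref{eq:sigma} with $D=2d$.

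\begin{proposition}\label{prop:swap}
Let $M^0,M^1$ be admissible matrices whose entries have the same laws except in the positions $(i,j)$ with $j\in J$, for one row $i$. Let $0\le H\le1$ be supported on $\cG$. Then
\[
\nu_{M^1}(H)\le\nu_{M^0}\big((1+\eta)H\big)+n^{-L},\qquad\eta=C\big(n^{-1}+n\|V_i\|^4\big).
\]
If $|J|\le2$ and $i\notin J$, one may instead take $\eta=Cn^{-2}\log^8n$.
\end{proposition}

\begin{proof}
We may take $i=n$ and use the notation \eqref{eq:blocks}. Condition on $(A,\Bc)$, which is common to both matrices. At a cost of $n^{-L}$, we assume the conclusion of Proposition \ref{prop:structure}. Almost surely, $\Bc,A\Bc,\dots,A^{n-2}\Bc$ are linearly independent.

\emph{Step 1: subspaces and divisors.} Put $a(t)=\det(t-A)$ and $\Bw(t)=\adj(t-A)\Bc$. The entries of $\Bw$ span the polynomials of degree at most $n-2$. The characteristic polynomial of $M$ is $\chi=(t-h)a-\Bx^{\Tr}\Bw$, and
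\begin{equation}\label{eq:kernel}
(t-M)\binom{\Bw(t)}{a(t)}=\chi(t)\,\Be_n.
\end{equation}
Let $q$ be a real monic polynomial of degree $d$. Reduce \eqref{eq:kernel} modulo $q$ and take coefficients. We obtain an $n\times d$ matrix $Y$ of rank $d$, depending only on $(A,\Bc,q)$, and a companion matrix $C_q$ of $q$. The first $n-1$ rows of $MY-YC_q$ vanish, and the last row vanishes exactly when $q\mid\chi$.

Orthonormalizing $Y$ gives a pair $(V,T)$, determined by $(A,\Bc,q)$ up to a change of basis. Write $H(q)$ for the average of $H(V,T)$ over bases. Then $\nu_M(H)=\E\sum_{q\mid\chi}H(q)$. When $H(q)\neq0$ we have $(V,T)\in\cG$, so the roots of $q$ have modulus at most $K_0\sqrt n$.

\emph{Step 2: the Kac--Rice formula.} The linear map $\Bx\mapsto\Bx^{\Tr}\Bw\bmod q^2$ is onto $\R[t]/(q^2)$, which has dimension $D=2d$. It can therefore be written as $\Bx\mapsto\Lambda(\Bx^{\Tr}U)$, where $U$ has orthonormal columns and $\Lambda:\R^D\to\R[t]/(q^2)$ is an isomorphism. Define $\Theta$ and $\Bb$ by
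\[
t\,\Lambda(\By)=\Lambda(\By\Theta),\qquad\Lambda(\Bb)=a\bmod q^2.
\]
The identity $t\Bw=A\Bw+a\Bc$ becomes \eqref{eq:solution}, and the characteristic polynomial of $\Theta$ is $q^2$. So $(U,\Theta,\Bb)$ is a solution when $H(q)\neq0$. Moreover,
\[
\chi\bmod q^2=\Lambda\big(\Bb(\Theta-h)-\Bx^{\Tr}U\big).
\]

The map $(q,\Bx)\mapsto\chi\bmod q$ is a submersion in $\Bx$. At a zero, its derivative in $q$ is multiplication by $-\chi/q$ on $\R[t]/(q)$. The determinant of multiplication by a polynomial $f$ on this space is the resultant $\Res(q,f)$. Let $p$ be the density of $\Bx^{\Tr}U$. For fixed $h$ and any $F\ge0$, the coarea formula gives
\begin{equation}\label{eq:KR}
\E_{\Bx}\sum_{q\mid\chi}F(q,\Bx^{\Tr}U)=\iint F(q,\By')\,p(\By')\,\frac{|\Res(q,f)|}{|\det\Lambda|}\,df\,dq,
\end{equation}
where $\By'=\Bb(\Theta-h)-\Lambda^{-1}(qf)$. Here $f$ runs over real polynomials of degree less than $d$, and $df,dq$ are Lebesgue measures on coefficients. We have used that $(r,f)\mapsto r+qf$, with $\deg r<d$, has determinant one.

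Let $\psi_q$ be the image of $|\Res(q,f)|\,df/|\det\Lambda|$ under $f\mapsto\Bb\Theta-\Lambda^{-1}(qf)$. This measure does not depend on the last row. It is supported on a $d$-dimensional affine subspace $\mathcal A_q$, and its density there is the absolute value of a polynomial of degree at most $d$.

Let $\omega$ be $n^{-L}$ times the density of $n\mathbf g$, where $\mathbf g$ is a standard Gaussian vector in $\R^D$. Apply \eqref{eq:KR} with $h=0$ and with $\Bx$ Gaussian of covariance $n^2I$. A polynomial of degree $n$ has at most $n^d$ monic divisors of degree $d$, so
\begin{equation}\label{eq:omega}
\iint\omega\,d\psi_q\,dq\le n^{d-L}.
\end{equation}
This bound will absorb all additive errors.

\emph{Step 3: the diagonal entry.} Take $e$ and $E$ from Proposition \ref{prop:structure}(iii), and let $|h|\le\log n$. Then $1-he$ is a unit modulo $q^2$, and $\Res(q,1-he)^2=\det(I-hE)$. Substitute $f\mapsto(1-he)f\bmod q$ in \eqref{eq:KR}. The inner integral becomes
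\[
\int F(q,\By_h)\,p(\By_h)\det(I-hE)\,\psi_q(d\By),\qquad\By_h=\By-h\big(\By E+\Bb(I-\Theta E)\big).
\]
Discarding the terms with $|h|>\log n$ or $\|\Bx^{\Tr}U\|>n$ changes $\nu_M(H)$ by at most $n^{-L}$. Up to this error, the conditional value of $\nu_{M^a}(H)$ is therefore
\begin{equation}\label{eq:pstar}
\int H(q)\int p_a^*\,d\psi_q\,dq,\qquad p^*_a(\By)=\E_h\big[p_a(\By_h)\det(I-hE);\ |h|\le\log n,\ \|\By_h\|\le n\big].
\end{equation}
Here $p_a$ and the law of $h$ are those of the last row of $M^a$.

\emph{Step 4: comparison.} Let $\kappa=n^{-1}$ in general, and let $\kappa=n^{-2}\log^4n$ if $|J|\le2$ and $n\notin J$. We claim that
\begin{equation}\label{eq:pointwise}
|p_1^*-p_0^*|\le C\kappa(1+\|\By\|^4)\varphi+\omega,\qquad\varphi\le2p_0^*+\omega.
\end{equation}
Apply Lemma \ref{lem:edgeworth} with a sufficiently large exponent. For $\|\By\|>\log n$, the functions $p_0^*$, $p_1^*$ and $\varphi$ are all at most $\omega/2$. Note here that $p_a^*$ vanishes for $\|\By\|>3n$.

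For $\|\By\|\le\log n$, the coefficient of $h$ in $\By_h$ has norm $O(n^{-1/2}\log n)$. Hence, on $|h|\le\log n$, the function
\[
h\mapsto\varphi(\By_h)(1+P_a(\By_h))\det(I-hE)
\]
equals $(1+o(1))\varphi(\By)$, and its third derivative is at most $n^{-3/2+o(1)}\varphi(\By)$ in modulus. The first fact gives the second inequality in \eqref{eq:pointwise}. For the first inequality, changing $P_0$ to $P_1$ costs $C\kappa(1+\|\By\|^4)\varphi(\By)$, by Lemma \ref{lem:edgeworth}. The law of $h$ changes only if $n\in J$. Its mean and variance do not change, so by Taylor's theorem this costs at most $n^{-3/2+o(1)}\varphi(\By)$. The claim follows.

All norms on the space of polynomials of degree at most $d$ on $\R^d$ are equivalent. Therefore
\begin{equation}\label{eq:moment}
\int(1+\|\By\|^4)\varphi\,d\psi_q\le C\big(1+\dist(0,\mathcal A_q)^4\big)\int\varphi\,d\psi_q.
\end{equation}
To bound the distance, let $V'$ be the first $n-1$ rows of $V$. As $(V,T)\in\cG$, the least singular value of $V'$ is at least $1/2$. So there is $\tilde\Bx$ with $\tilde\Bx^{\Tr}V'=V_nT$ and $\|\tilde\Bx\|\le2K_0\sqrt n\|V_n\|$. The matrix with last row $(\tilde\Bx^{\Tr},0)$ satisfies $MV=VT$, so $q$ divides its characteristic polynomial. This says that $\tilde\Bx^{\Tr}U\in\mathcal A_q$. Hence $\dist(0,\mathcal A_q)\le C\sqrt n\|V_n\|$.

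Combining \eqref{eq:pointwise} and \eqref{eq:moment}, we get
\[
\int p_1^*\,d\psi_q\le\Big(1+C\kappa\big(1+n^2\|V_n\|^4\big)\Big)\int p_0^*\,d\psi_q+C\int\omega\,d\psi_q.
\]
On $\cG$ we have $n^2\|V_n\|^4\le C\log^4n$. The proposition now follows from \eqref{eq:omega} and \eqref{eq:pstar}.
\end{proof}

\section{Rotational Invariance}\label{sec:kac}

Let $\tN$ have iid entries distributed as $\zeta$, and write $\nu=\nu_{\tN}$. Let $\pi$ be the uniform probability measure on $\mathcal V$, let $m$ be the marginal of $\nu$ on $T$, and put $\bar\nu=\pi\otimes m$. This is the average of $\nu$ under $V\mapsto OV$.

\begin{theorem}\label{thm:smooth}
Fix $d$ and assume \eqref{eq:sigma} with $D=2d$. For every measurable $0\le H\le1$,
\begin{align}
\nu(H)&\le(1+\eps_n)\bar\nu(H)+n^{-L},&\bar\nu(H)&\le(1+\eps_n)\nu(H)+n^{-L},\label{eq:A}\\
\nu(H)&\le C\nu_G(H)+n^{-L},&\nu_G(H)&\le C\nu(H)+n^{-L}.\label{eq:B}
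\end{align}
\end{theorem}

A \emph{Kac rotation} is a rotation of one of the $\binom n2$ coordinate planes. We use the spectral gap of Kac's walk on $SO(n)$, due to Janvresse \cite{Jan} and computed exactly by Maslen \cite{Mas}. Applied to functions of the first $d$ columns, it reads as follows.

\begin{theorem}[\cite{Jan,Mas}]\label{thm:kac}
Let $V$ have law $\pi$, and let $R$ be an independent Kac rotation with uniformly random plane and angle. For all $u\in L^2(\pi)$,
\[
\Var u(V)\le Cn\,\E\big(u(RV)-u(V)\big)^2.
\]
\end{theorem}

The law of $\tN$ is absolutely continuous with respect to that of $G$, and $\nu_G$ is rotation invariant. Hence $\nu$ has a density $f(V,T)$ with respect to $\bar\nu$, and $\int f\,d\pi=1$ for almost every $T$.

\begin{lemma}\label{lem:conc}
Suppose that $\nu(\cS)\le e^\eta\nu(R\cS)+\delta$ for all Borel sets $\cS$ and all Kac rotations $R$, acting on $V$. Let $j\ge1$ be an integer, and suppose that $\eps:=C_3j\eta\sqrt n\le1/10$, where $C_3$ is a large constant. Then
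\[
\int\Big[(f-e^{2\eps})_++(e^{-2\eps}-f)_+\Big]d\bar\nu\le C\big(n^de^{-j}+\delta/\eta^2\big).
\]
\end{lemma}

\begin{proof}
Put $\delta(T)=\E_R\int(f(V,T)-e^\eta f(RV,T))_+\,d\pi$. The hypothesis gives $\int\delta(T)\,dm\le\delta$. Fix $T$, and put $\gamma=e^{-j}+2\delta(T)/\eta^2$. It suffices to bound the integral over $\pi$ by $C\gamma$, so we may assume $\gamma\le1/10$.

Let $f_0$ be a median of $f=f(\cdot,T)$, and let $b=C_3\eta\sqrt n$. We use two elementary facts. First, for $x\ge y\ge0$,
\begin{equation}\label{eq:sqrt}
(\sqrt x-\sqrt y)^2\le2\eta^2y+2(x-e^\eta y)_+.
\end{equation}
Second, $\E u^2\le2\Var u$ whenever $u$ vanishes on a set of measure at least $1/2$. Note also that the pair $(V,RV)$ is exchangeable.

For $a\ge f_0$, put $w(a)=\int_{f>a}f\,d\pi$ and apply Theorem \ref{thm:kac} to $u=(\sqrt f-\sqrt a)_+$. The increment of $u$ vanishes unless the larger of the two values of $f$ exceeds $a$. By \eqref{eq:sqrt},
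\[
\frac{b^2}{16}\,w(ae^b)\le\E u^2\le Cn\big(\eta^2w(a)+\delta(T)\big).
\]
For large $C_3$ this gives $w(ae^b)\le w(a)/e+\delta(T)/\eta^2$. After $j$ iterations, $w(f_0e^\eps)\le\gamma$. Since $\int f\,d\pi=1$, it follows that $f_0\ge e^{-\eps}(1-\gamma)$.

For $f_0e^{-\eps}\le a\le f_0$, put $w'(a)=\pi(f<a)$ and take $u=(\sqrt a-\sqrt f)_+$. In the same way,
\[
\frac{b^2}{16}\,a\,w'(ae^{-b})\le\E u^2\le Cn\big(\eta^2a\,w'(a)+\delta(T)\big).
\]
As $a\ge1/2$, iteration gives $w'(f_0e^{-\eps})\le2\gamma$. Hence $f_0\le e^\eps(1+C\gamma)$. The two tail bounds and the two bounds on $f_0$ prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
By \eqref{eq:good}, when we compare admissible matrices we may restrict all test functions to $\cG$.

For \eqref{eq:B}, pass from $\tN$ to $G$, or from $G$ to $\tN$, one row at a time. By Proposition \ref{prop:swap}, the accumulated factor on $\cG$ is at most
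\[
\prod_{i=1}^n\Big(1+C\big(n^{-1}+n\|V_i\|^4\big)\Big)\le C.
\]

For \eqref{eq:A}, let $R$ be a rotation of the coordinate plane $\{i,i'\}$. Let $M$ be obtained from $\tN$ by making all entries in rows $i,i'$ and columns $i,i'$ standard Gaussian. Then $RMR^{\Tr}$ has the law of $M$, so $\nu_M$ is invariant under $V\mapsto RV$.

To pass between $\tN$ and $M$, we replace two whole rows, and two off-diagonal entries in each of the other $n-2$ rows. By Proposition \ref{prop:swap}, each whole row costs a factor $1+Cn^{-1}\log^4n$ on $\cG$. Each of the other rows costs $1+Cn^{-2}\log^8n$. Going from $\tN$ to $M$, rotating, and going back, we find that
\[
\nu(\cS)\le e^\eta\nu(R\cS)+n^{-L'},\qquad\eta=Cn^{-1}\log^8n,
\]
for every fixed $L'$. Apply Lemma \ref{lem:conc} with $L'=L+3$ and $j=\lceil(L+d+1)\log n\rceil$. Then $\eps=O_L(n^{-1/2}\log^9n)$, so $e^{2\eps}\le1+\eps_n$, and \eqref{eq:A} follows.
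\end{proof}

\section{Completing the Proofs and Deducing the Corollaries}\label{sec:complete}

Fix $k$, and let $c_0$ be small enough for all $d\le2k$. Put $\sigma=e^{-c_0n}$ and $\tN=(N+\sigma G)/\sqrt{1+\sigma^2}$, with $G$ independent of $N$.

\subsection{Removing the Gaussian component}
We use \eqref{eq:gap} and the following bound of Tao and Vu.

\begin{theorem}[Follows from Theorem 2.1 in \cite{TV08}]\label{thm:TV}
For every $a>0$ there exists $B>0$ such that $\P(\|(N-z)^{-1}\|\ge n^B)=O(n^{-a})$, uniformly in $|z|\le n$.
\end{theorem}

\begin{lemma}\label{lem:perturb}
With overwhelming probability, the eigenpairs of $N$ and $\tN$ can be matched so that $|\lambda_j-\tilde\lambda_j|$ and $\|\Bv_j-\tilde\Bv_j\|$ are at most $e^{-c_0n/2}$ for all $j$, and real eigenvalues are matched with real eigenvalues.
\end{lemma}

\begin{proof}
Fix $L$. Each assumption below fails with probability $O(n^{-L})$. Assume that $\|N\|,\|G\|\le K_0\sqrt n$. By \eqref{eq:gap}, assume that $\Delta(N)>2r$, where $r=n^{-a}$ for a suitable $a=a(L)$. Let $\mathbb D$ be the disk of radius $2K_0\sqrt n$ about the origin. By Theorem \ref{thm:TV}, Fubini's theorem and Markov's inequality, assume that $\|(N-z)^{-1}\|\le n^B$ on $\mathbb D$ outside a set of area $r^4n^{-4}$, for a suitable $B=B(L)$.

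We have $\|(N-z)^{-1}\|\le\|N-z\|^{n-1}/|\det(N-z)|$. So the positive part of $\log\|(N-z)^{-1}\|$ has norm at most $n^2$ in $L^2(\mathbb D)$. By the Cauchy--Schwarz inequality, its average over any disk of radius $r$ in $\mathbb D$ is at most $B\log n+1$.

The function $(z-\lambda_j)(z-N)^{-1}$ is holomorphic for $|z-\lambda_j|\le r$, and its value at $\lambda_j$ is the spectral projection $\Pi_j$. The logarithm of its norm is subharmonic. Hence $\|\Pi_j\|\le3n^B$ for all $j$. It follows that the resolvent of $N$ has norm $n^{O_L(1)}$ on each circle $|z-\lambda_j|=r$.

Since $\|\tN-N\|\le C\sigma\sqrt n$, Cauchy's formula shows that $\tN$ has exactly one eigenvalue $\tilde\lambda_j$ inside each circle. It also shows that $|\tilde\lambda_j-\lambda_j|$ and $\|\widetilde\Pi_j-\Pi_j\|$ are at most $\sigma n^{O_L(1)}$. Take $\tilde\Bv_j=\widetilde\Pi_j\Bv_j/\|\widetilde\Pi_j\Bv_j\|$, which has the correct random sign or phase. A real $\lambda_j$ is matched with a real eigenvalue by conjugation symmetry. A non-real $\lambda_j$ has imaginary part at least $r$ in modulus, so $\tilde\lambda_j$ is non-real.
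\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:ginibre}]
Any $k$ distinct eigenvalues of $\tN$, together with their conjugates, determine a real invariant subspace of some dimension $d\le2k$. If $(V,T)$ represents this subspace, then its eigenpairs are $(\lambda,V\Bw)$, where $T\Bw=\lambda\Bw$.

Let $H_d(V,T)$ count the $k$-tuples of such pairs that lie in $\cS$ and whose eigenvalues and conjugates exhaust the spectrum of $T$, averaged over signs and phases. Then $H_d\le(2k)^k$, and
\[
\mu_{\tN}(\cS)=\sum_d\nu(H_d),\qquad\bar\mu_{\tN}(\cS)=\sum_d\bar\nu(H_d),\qquad\mu_G(\cS)=\sum_d\nu_G(H_d).
\]
So Theorem \ref{thm:smooth} gives both theorems for $\tN$, with $\cS^+$ replaced by $\cS$. The matching in Lemma \ref{lem:perturb} is preserved when all eigenvectors are rotated by $O$. It therefore transfers the inequalities to $N$, with $c=c_0/3$.
\end{proof}

\subsection{Single eigenvectors}

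\begin{proof}[Proof of Corollary \ref{cor:real}]
The expected number of real eigenvalues of $G$ is asymptotic to $\sqrt{2n/\pi}$ \cite{EKS}. By \eqref{eq:B} with $d=1$ and Lemma \ref{lem:perturb}, it is of order $\sqrt n$ for $\tN$ and $N$. By \eqref{eq:A}, the normalized real part of $\mu_{\tN}$ is within $C\eps_n$, in total variation, of a law under which the vector is uniform. By Lemma \ref{lem:perturb}, it can be coupled with the normalized real part of $\mu_N$ to within $e^{-c_0n/2}$, outside an event of probability $n^{-L}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:typical}]
By Lemma \ref{lem:perturb} and Theorem \ref{thm:smooth}, it suffices to treat a pair $(\lambda,\Bv)$ with law $\bar\mu_{\tN}/n$. We first show that, with probability $1-o(1)$,
\begin{equation}\label{eq:isotropic}
\lambda\notin\R\qquad\text{and}\qquad|\Bv^{\Tr}\Bv|\le n^{-1/2}\log^{2/3}n.
\end{equation}
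This event is rotation invariant, so by \eqref{eq:B} it is enough to check it for $G$.

By Edelman's calculation \cite{Ed}, the marginal of $\nu_G$ on $T\in\R^{2\times2}$ has density $e^{-\|T\|_F^2/2}$ times a function of the eigenvalues of $T$. Write
\[
T=\begin{pmatrix}x+p&r+s\\ r-s&x-p\end{pmatrix},\qquad\varrho^2=p^2+r^2.
\]
Its eigenvalues are $x\pm iy$ with $y^2=s^2-\varrho^2$, and $|\Bv^{\Tr}\Bv|=\varrho/|s|\le\varrho/|y|$. Given the eigenvalues, $(p,r)$ has density proportional to $e^{-2\varrho^2}/\sqrt{y^2+\varrho^2}$. Hence $\varrho\le\log^{1/3}n$ with probability $1-o(1)$. By the circular law, $|\operatorname{Im}\lambda|\ge\sqrt n/\log^{1/3}n$ with probability $1-o(1)$. This proves \eqref{eq:isotropic}.

For non-real $\lambda$, rotation and phase invariance allow us to write
\[
\Bv=e^{i\phi}O(\Be_1\cos\vartheta+i\Be_2\sin\vartheta),\qquad\cos2\vartheta=|\Bv^{\Tr}\Bv|,\quad0\le\vartheta\le\pi/4.
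\]
Here $\phi$ is uniform, $O$ is Haar distributed, and $\phi,O,\vartheta$ are independent. The uniform vector $\Bu$ has the same representation with an angle $\vartheta'$, and $\E|\Bu^{\Tr}\Bu|^2=2/(n+1)$. Use the same $\phi$ and $O$ for both vectors. With probability $1-o(1)$, both angles are within $Cn^{-1/2}\log^{2/3}n$ of $\pi/4$. On this event $|\Bb^{\Tr}(\Bv-\Bu)|\le C|\vartheta-\vartheta'||\Bb^{\Tr}\Bu|$ for all real $\Bb$, which gives \eqref{eq:typical}.

The three limit laws hold for $\Bu$, which is a normalized complex Gaussian vector. They pass to $\Bv$ by \eqref{eq:typical} with $\Bb=\Be_j$ and $\Bb=\mathbf 1$.
\end{proof}

\subsection{Controllability}

\begin{proof}[Proof of Corollary \ref{cor:control}]
The function $F_\alpha$ is $1$-Lipschitz. For $\Bu$ uniform on the real sphere, $F_\alpha(\Bu)\to m_\alpha$ in probability, by the law of large numbers. By concentration on the sphere, $\P(|F_\alpha(\Bu)-m_\alpha|>\delta/2)$ is exponentially small.

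Every unit vector has the form $e^{i\phi}(\Bu_1\cos\vartheta+i\Bu_2\sin\vartheta)$ with $\Bu_1,\Bu_2$ real and orthonormal. The value of $F_\alpha$ on it is at least $\min(F_\alpha(\Bu_1),F_\alpha(\Bu_2))$.

Let $\cS$ be the set of pairs $(\lambda,\Bv)$ with $\|\Bv\|=1$ such that either $F_\alpha(\Bv)<m_\alpha-\delta$, or $\Bv$ is real and $F_\alpha(\Bv)>m_\alpha+\delta$. Fix $\lambda$ and a unit vector $\Bw$. If $(\lambda,O\Bw)\in\cS^+$, then $|F_\alpha(O\Bu)-m_\alpha|>\delta/2$ for one of three fixed real unit vectors $\Bu$. These are the two vectors in the above representation of $\Bw$, and the normalized real part of $\Bw$. Hence $\bar\mu_N(\cS^+)$ is exponentially small, and Theorem \ref{thm:main} gives $\mu_N(\cS)\le2n^{-L}$.
\end{proof}

\end{document}
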